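\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\Th}{\Theta}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Analytic capacity and projections]{Analytic capacity and projections in an arbitrary set of directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the curvature of a planar measure is controlled by the $L^3$ norms of its projections in any set of directions of positive measure. Hence the support of such a measure has positive analytic capacity. No regularity of the measure or of the set of directions is required. We apply this to Cauchy independence and to super-additivity of analytic capacity. We need one measure that serves all the directions, so Vitushkin's question on Favard length itself remains open.
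\end{abstract}

\maketitle

\section{Introduction}

Measures in this paper are positive and, apart from blow-up limits, finite with compact support in the plane. Following Reznikov and Volberg \cite{RV}, we say that measures $\mu_j$ are {\it Cauchy independent} if their Cauchy operators $\mathcal C_{\mu_j}$ are uniformly bounded in $L^2(\mu_j)$ and the Cauchy operator of $\mu=\sum\mu_j$ is bounded in $L^2(\mu)$. In \cite{RV} this notion is tied to super-additivity of the {\it analytic capacity} $\gamma$, which is proved there for subsets of separated discs centered on a line. Here we obtain both properties from projections.

For $\theta\in[0,\pi)$ let $\pi_\theta\mu$ be the image of $\mu$ under $(x,y)\mapsto x\cos\theta+y\sin\theta$. By $\|\pi_\theta\mu\|_p$ we mean the $L^p$ norm of its density, or $\infty$ if there is no density. The {\it curvature} of $\mu$ is $c^2(\mu)=\iiint R^{-2}\,d\mu\,d\mu\,d\mu$, where $R$ is the circumradius of a triple of points ($R=\infty$ for degenerate triples).

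\subsection{Projections and analytic capacity}

Vitushkin conjectured that $\gamma(E)>0$ exactly when $E$ has projections of positive length in a set of directions of positive measure. For sets of finite length this is true, the last step being due to David \cite{Da}. In general, positive capacity does not force large projections \cite{Ma,JM}. Whether large projections force positive capacity is unknown, see \cite{To3}.

The closest result to ours is due to Chang and Tolsa \cite{CT}, who built on \cite{MO}. They proved that $\gamma(E)>0$ if $E$ carries a measure $\mu\ne0$ with $\int_I\|\pi_\theta\mu\|_2^2\,d\theta<\infty$ for an {\it interval} $I$. In Vitushkin's problem the set of directions is merely measurable. D\k{a}browski \cite{D1} treated such sets when $\mu$ is Ahlfors regular and has bounded projections. See \cite{D2} for the Favard length of Ahlfors regular sets, and \cite{DV} for intervals of directions at all scales.

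Our main result assumes nothing about the structure of the measure or of the set of directions.

\begin{theorem}\label{main}
There are absolute constants $A,C$ such that for every measure $\mu$ and every measurable $G\subset[0,\pi)$ with $|G|>0$,
$$
c^2(\mu)\le C|G|^{-A}\sup_{\theta\in G}\|\pi_\theta\mu\|_3^3 .
$$
\end{theorem}

\begin{theorem}\label{cap}
If $\mu\neq0$ is supported on a compact set $E$ and $|G|>0$, then
$$
\gamma(E)\ge c\,|G|^{A/2}\Big(\frac{\|\mu\|}{\sup_{\theta\in G}\|\pi_\theta\mu\|_3}\Big)^{3/2}.
$$
In particular, if $\gamma(E)=0$, then $\pi_\theta\mu\notin L^3$ for almost every $\theta$.
\end{theorem}

\begin{remark}
We ask for more integrability than \cite{CT}, so neither theorem contains the other. Our proof is by contradiction and gives no value of $A$.
\end{remark}

\subsection{Cauchy independence and super-additivity}

\begin{theorem}\label{indep}
Let $\mu=\sum\mu_j$, and suppose that $\|\pi_\theta\mu\|_\infty\le1$ for all $\theta\in G$, where $|G|>0$. Then the $\mu_j$ are Cauchy independent, and $\|\mathcal C_\mu\|\le C|G|^{-A/2}$. If $\mu_j$ is supported on $E_j$ and $\|\mu_j\|\ge c_0\gamma(E_j)$, then
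$$
\gamma\Big(\bigcup E_j\Big)\ge c\,c_0|G|^{A/2}\sum\gamma(E_j).
$$
\end{theorem}

To prove Theorem \ref{main} we use all the complex coordinates $x+\tau y$ at once, a device familiar from tomography \cite{No}. The logarithm of the curvature is then subharmonic in $\tau$, and projections control its boundary values. This is not enough, since nothing is known off $G$. We show that the subharmonicity is strict in a uniform sense. In the case of equality the Cauchy transform would change with $\tau$ only by a scalar factor. We find two overlapping horizontal layers of the measure and follow a path along which this factor becomes small. The overlap then decreases no faster than the factor, while geometry forces it to decrease faster.

The following known estimates are used throughout. Put
\begin{gather*}
\Th(p,r)=\frac{\mu(B(p,r))}r,\qquad \Delta(p,r)=|\Th(p,r)-\Th(p,2r)|,\\
\beta(p,r)^2=\inf_{\text{lines }\ell}\ \frac1{r^3}\int_{B(p,r)}\dist(q,\ell)^2\,d\mu(q).
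\end{gather*}

\begin{theorem}\label{known}
Let $\Th(p,r)\le1$ for all $p,r$. Let $K$ be a bounded odd kernel with $|\nabla^jK(z)|\le|z|^{-1-j}$ for $j=0,1,2$. Then
$$
\iint_0^\infty(\beta^2\Th+\Delta^2)\,\frac{dr}r\,d\mu+\|K*\mu\|^2_{L^2(\mu)}\lesssim c^2(\mu)+\|\mu\|.
$$
\end{theorem}

The bound for $\beta^2\Th$ is due to Azzam and Tolsa \cite{AT}, and the bound for $\Delta^2$ to Tolsa (the last section of \cite{To2}). The bound for $K*\mu$ follows from the first one and the Main Lemma of Girela-Sarri\'on \cite{GS}.

\section{Curvature of affine images}

Until Section \ref{cons}, $\mu\ne0$ has a smooth density. For $z=(x,y)$ and $\tau=t+ib$, $b>0$, put $z_\tau=x+\tau y$ and
$$
F_\tau(p)=\int\frac{d\mu(q)}{(p-q)_\tau},\qquad \ka(\tau)=\|F_\tau\|^2_{L^2(\mu)}.
$$
By the {\it $\tau$-picture} we mean the plane with coordinates $X=(x+ty)/b$ and $y$, and with the measure $\mu/b$. There $F_\tau$ is the usual Cauchy transform, and by Melnikov's identity \cite{Me} the curvature equals $6\ka(\tau)/b$.

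Integrating first in $x$, we see that $F_\tau$ extends continuously to real $t$. Let $\rho_t$ be the density of the image of $\mu$ under $z\mapsto z_t$. Then $\Re F_t/\pi$ is the Hilbert transform of $\rho_t$ at $p_t$, and $|\Im F_t|\le\pi\rho_t(p_t)$. Also $\int p_\tau F_\tau\,d\mu=\|\mu\|^2/2$. By the M.~Riesz theorem,
\begin{equation}\label{bdry}
0<\ka(t)\lesssim\|\rho_t\|_3^3\le\|\pi_\theta\mu\|_3^3,\qquad t=\tan\theta .
\end{equation}

The function $\tau\mapsto F_\tau\in L^2(\mu)$ is analytic. Put $L=\frac12\log\ka$ and $\zeta=\langle F',F\rangle/\ka$. Then
\begin{equation}\label{lap}
2\partial_\tau L=\zeta,\qquad \nabla^2L=2\|F'-\zeta F\|^2/\ka\ge0,
\end{equation}
where $\nabla^2$ is the Laplacian.

The {\it slope} of a pair $p,q$ is the number $t_{pq}$ with $(p-q)_{t_{pq}}=0$. For a triangle with slopes $t_1,t_2,t_3$ let $P(\tau)=\prod(\tau-t_j)$. Polarizing Melnikov's identity, we get a positive measure $\nu$ on triangles such that
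\begin{equation}\label{mel}
\langle F_\tau,F_{\tau'}\rangle=-(\tau-\overline{\tau'})^2\int\frac{d\nu}{P(\tau)\overline{P(\tau')}} .
\end{equation}
In particular $b|\zeta|\lesssim1$. The points $\tau^a=t+i2^ab$, $a\ge0$, are the {\it ancestors} of $\tau$.

\begin{lemma}\label{anc}
$\sqrt{\ka(\tau^a)}\le2^{5a/6}\sqrt{\ka(\tau)}$.
\end{lemma}

\begin{proof}
Let $\omega=\sum_j(\bar\tau-t_j)/(\tau-t_j)$, and let $\E$ be the mean with respect to $|P(\tau)|^{-2}d\nu$. Differentiating \eqref{mel} gives
$$
b\,\partial_b\log\ka=\Re\E\omega-1,\qquad b^2\nabla^2\log\ka=\E|\omega|^2-|\E\omega|^2-2 .
$$
Since $|\omega|\le3$, \eqref{lap} implies $|\E\omega|\le\sqrt7<8/3$.
\end{proof}

For a kernel $K$ and an integer $k$ we write, in the $\tau$-picture,
$$
K_k(p,\tau)=2^k\int K(2^k(p-q))\,\frac{d\mu(q)}b .
$$
Fix a smooth radial bump $\Omega$, equal to $1$ on $B(0,1)$ and to $0$ off $B(0,2)$. Put
$$
\Th_k=\Omega_k,\qquad f_k=(|y|^{1/2}\Omega)_k/\Th_k,
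$$
and let $\beta_k$ be the $\beta$-number of radius $2^{-k}$ in the picture. The letter $s_k=s_k(p,\tau)$ stands for any sequence of non-negative functions, not always the same, with
$$
\sum_k\int s_k^2\,d\mu\lesssim\ka(\tau).
$$

\begin{lemma}\label{sq}
Let $K$ be smooth with compact support. Then $\beta_k^2\Th_k\le s_k^2$ and $|K_k-K_{k+1}|\le s_k$. If $K$ is odd, then $|K_k|\le s_k$.
\end{lemma}

\begin{proof}
We may take $\tau=i$. Let $S(\mu)$ be one of the three square sums, and let $\Th^*(\mu)=\sup\Th(p,r)$. We first show that $S\lesssim c^2(\mu)+(\Th^*)^2\|\mu\|$. For $\beta$ this is Theorem \ref{known}. For odd $K$ apply that theorem to $\sum\pm2^kK(2^kz)$ with random signs.

Let $K$ be even. For a dyadic square of side $2^{-k}$, take the best line $\ell$ for a large concentric disc, and let $e$ be its direction. Since $|K(z)-K(|z|e)|\lesssim\dist(z,\R e)$, on this square we may replace $K$ by a radial kernel. The error is $\lesssim\beta\sqrt\Th+2^k\Th\dist(p,\ell)$, where $\beta,\Th$ refer to the large disc. Its square sum is controlled by that of $\beta\sqrt\Th$. For a radial kernel, $|K_k-K_{k+1}|\lesssim\int_0^C\Delta(p,r2^{-k})\,r\,dr$.

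It remains to remove the second term. Let $\mu'$ be smooth with $\|\mu'\|=\|\mu\|$. Approximate it by $2^j$ equal point masses at mutual distances $\gtrsim2^{-j/2}$. Replace each of them by a copy of $\mu$, with size and mass multiplied by $2^{-j}$. Triangles with exactly two vertices in one copy contribute $O(j2^{-j})$ to the curvature. So, as $j\to\infty$, the new measure has
$$
c^2\to c^2(\mu')+c^2(\mu),\qquad \liminf S\ge S(\mu')+S(\mu),
$$
and $\limsup\Th^*\le\max(\Th^*(\mu'),\Th^*(\mu))$. Iterating, we get $nS(\mu)\lesssim nc^2(\mu)+\Th^*(\mu)^2\|\mu\|$ for every $n$.
\end{proof}

Suppose now that $K$ is supported in a horizontal strip and satisfies $|\partial_X^j\partial_y^lK|\lesssim(1+|X|)^{-2-j}$. Cutting it dyadically in $|X|$, we get uniformly smooth kernels $K^a$, supported in $|X|\le2$, with
\begin{equation}\label{tails}
K_k(p,\tau)=\sum_{a\ge0}2^{-a}K^a_k(p,\tau^a).
\end{equation}
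By Lemma \ref{anc}, Lemma \ref{sq} holds for these kernels too.

\begin{lemma}\label{flat}
Let $Y$ be a compact set missing the $X$-axis. There are a smooth $\Gamma\ge\1_Y$, with compact support missing the axis, and an integer $l$ such that $w_k:=\Gamma_k/\Th_{k-l}\lesssim f_{k-l}$ and
$$
(\1_Y)_k\,\Th_{k-l}\le s_k^2\quad\text{wherever } w_k\le c.
$$
Consequently $|K_k|\le s_k\sqrt{w_k}$ everywhere, if $K$ is smooth, odd and supported in $Y$.
\end{lemma}

\begin{proof}
Let $k=0$ and $p=0$. Let $Y\subset B(0,r)$ with $r\ge1$, and let $\delta$ be small. Take $\Gamma\ge1$ on $\{|z|\le8r,\ |y|\ge\delta\}$, supported in $B(0,2^l)$. We may assume that $\Th_{-l}$ is much larger than $s_0$. Then the densities at dyadic radii between $\delta$ and $2^l$ are nearly equal, and $\beta_{-l}^2\ll\Th_{-l}$. So the best line passes within $O(\delta)$ of $0$. If $w_0$ is small, it also passes within $O(\delta)$ of a point with $|X|\ge1/2$, $|y|\le\delta$. Hence it stays away from $Y$, and $(\1_Y)_0\lesssim\beta_{-l}^2$.

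For the last claim, multiply this bound by $(\1_Y)_k\le\Gamma_k$ if $w_k\le c$, and use $|K_k|\le s_k$ otherwise.
\end{proof}

\section{Beginning the proof of Theorem \ref{main}}

Let $\tau_s$ be a Brownian motion started at $i$. By \eqref{lap},
$$
L(\tau_s)-L(i)=Y_s+\mathcal A_s,\qquad d\langle Y\rangle=|\zeta|^2ds,\qquad d\mathcal A=\|F'-\zeta F\|^2\ka^{-1}ds,
$$
where $Y$ is a local martingale. Let $T_B$ be the first time when the path hits $\R$ or $\ka$ leaves $(1/B,B)$. We call a sequence $\mu_n$ with $\ka_n(i)=1$ {\it critical} if for every $B>1$
$$
\mathbb P(\tau_{T_B}\in\R)+\E\mathcal A_{T_B}\to0 .
$$

\begin{prop}\label{key}
There is no critical sequence.
\end{prop}

Let us deduce Theorem \ref{main}, assuming this for now. Both terms above increase with $B$. So there are $B,\delta$ such that their sum is at least $\delta$ for every normalized $\mu$. For small $\alpha>0$,
$$
\E\Big[e^{-\alpha L(\tau_{T_B})}\big(1-\tfrac12\1_{\R}(\tau_{T_B})\big)\Big]\le1-\alpha\delta+C_B\alpha^2\le1 .
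$$
Passing to the $\tau$-picture, we have the same inequality from every starting point. Iterate it until the path hits $\R$, which takes finitely many steps almost surely. The hitting point is $\tan\theta$ with $\theta$ uniformly distributed, so
$$
\frac1\pi\int_0^\pi\ka(\tan\theta)^{-\alpha/2}\,d\theta\le2\ka(i)^{-\alpha/2}.
$$
With \eqref{bdry} this proves the theorem for smooth $\mu$, with $A=2/\alpha$. The general case follows by mollification, which does not increase $\|\pi_\theta\mu\|_3$, and by lower semicontinuity of $c^2$.

\medskip
From now on we suppose that a critical sequence exists. We omit the index $n$ and pass to subsequences freely. {\it All parameters are fixed before $n\to\infty$.}

We will {\it restart} the sequence several times. Suppose that for some $B$, with probability bounded below, the path reaches a given set before $T_B$. By the strong Markov property the set contains points whose pictures, once normalized, again form a critical sequence. In particular, we can restart in any fixed disc of the half-plane.

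By criticality, $F'-\zeta F\to0$ in $L^2$ on compact sets. Hence $F_\tau=\vf(\tau)F_i+o(1)$ locally uniformly, where $\vf$ is analytic and zero-free, and $b|\vf'/\vf|\lesssim1$.

\begin{lemma}\label{needle}
Fix $c>0$. Consider the triangles that, in the $\tau$-picture, have smallest angle $\asymp2^{-j}$ and have two sides whose directions differ by at least $c$. They contribute $\lesssim(1+j)^22^{-j}\ka(\tau)$ to $\ka(\tau)$.
\end{lemma}

\begin{proof}
For large $j$ the contribution is bounded by finitely many sums $2^{-j}\sum_k\int\Gamma_k\Gamma'_{k+j}\,d\mu$. Here $\Gamma,\Gamma'$ are bumps in an annulus, supported in separated sets of directions. We have
$$
\Gamma_k\Gamma'_{k+j}\le2\Gamma_k\Gamma'_k+2\Gamma_{k+j}\Gamma'_{k+j}+4|\Gamma_k-\Gamma_{k+j}|\,|\Gamma'_k-\Gamma'_{k+j}|.
$$
The first two terms count triangles with angles bounded below, so their sum is $\lesssim\ka$. Lemma \ref{sq} bounds the sum of the third by $Cj^2\ka$.
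\end{proof}

For $\chi\in C_c^\infty(\R\setminus\{0\})$ let $K=\chi(y)y/|z|^2$ and $U^\chi(\tau)=(K_k-K_{k+1})_k$. This is a harmonic function of $\tau$ with values in $\ell^2(L^2(\mu))$, and $\|U^\chi\|^2\lesssim\ka$. We call the sequence {\it quiet} if $\vf\equiv1$ and $\|U^\chi(\tau)-U^\chi(i)\|\to0$ locally uniformly, for a countable dense set of $\chi$.

\begin{lemma}\label{quiet}
There is a quiet critical sequence.
\end{lemma}

\begin{proof}
Put $u_m(t)=\log|\vf(t+i2^{-m})|$. Since $\log\vf$ is a Bloch function, $\int_0^1u_m^4\lesssim m^2$ by Makarov's estimate (see \cite{Po}). So there are closed sets $E\subset[0,1]$, of measure as close to $1$ as we wish, on which $|\vf(t+i\rho)|^2\lesssim\rho^{-1/2}$ for $\rho\le1$. We claim that
\begin{equation}\label{poly}
\int_E|\vf(t+ib)|\,dt\lesssim m^4,\qquad b=2^{-m}.
\end{equation}

Given a triangle, take the least dyadic $\rho\in[b,1]$ such that its slopes lie within $\rho$ of one point of $E$. Choose $t_0$ within $\rho$ of that point from a fixed $\rho$-net of $E$. If there is no such $\rho$, let $\rho=1$ and take any $t_0$ in the net. Put $\tau_0=t_0+i\rho$. Then $|P(\tau_0)|\lesssim\rho^3|P(i)|$ and
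$$
\int_E\frac{dt}{|P(t+ib)|}\lesssim\frac{m\rho J}{|P(\tau_0)|}.
$$
Here $J=\min(2^j,2^m)$ for the triangles of Lemma \ref{needle} in the $\tau_0$-picture. For the others $J=1$, because their three slopes are close together, and either $\rho=b$ or they are at distance $\gtrsim\rho$ from $E$. By \eqref{mel} and Lemma \ref{needle},
$$
\int_E|\langle F_{t+ib},F_i\rangle|\,dt\lesssim m^4\sum_{\rho,t_0}\rho^2\ka(\tau_0)\lesssim m^4\sum_\rho\rho^{1/2},
$$
which gives \eqref{poly}.

Thus $u_m^+/\sqrt m\to0$ in measure. Let $\omega$ be a smooth bump on $(0,1)$. We have $\int\omega u_m=O(1)$, and with the $L^4$ bound this gives $\int\omega u_m^2=o(m)$. By Green's formula,
$$
\int\!\!\int_{2^{-m}}^1\omega(t)\,|b\vf'/\vf|^2\,\frac{db}b\,dt=o(m).
$$
Hence there are larger and larger hyperbolic discs on which the oscillation of $\log\vf$ tends to $0$. Restarting near their centers and taking a diagonal sequence, we get $\vf\equiv1$.

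Now $\|U^\chi\|\lesssim1$ on every compact set, with a constant independent of the set. So the same integral of $\|b\nabla U^\chi\|^2$ is $O(1)$, and we restart once more.
\end{proof}

The next argument is in the spirit of the classification of symmetric measures by Mattila and Preiss \cite{MP}.

\begin{lemma}\label{blow}
For a quiet sequence there is $\delta>0$ such that the triangles with all angles $\ge\delta$ carry half of $c^2(\mu)$. Choose such a triangle at random according to its curvature. Let $p$ be a vertex, and let its diameter lie in $(2^{-k-1},2^{-k}]$. Move $p$ to $0$, dilate by $2^k$, and multiply the measure by $2^k/\Th_{k-1}(p,i)$. Along a subsequence the resulting measures and triangles converge in law, and the limit measure is almost surely of the form $dx\otimes d\sigma(y)$, $\sigma\ne0$.
\end{lemma}

\begin{proof}
Triangles with all $|t_j|\ge\la$ contribute $\lesssim\la^{-2}\ka(i\la)$ to $\ka(i)$. Those whose slopes lie in $[-2\la,2\la]$ and within $\rho$ of each other contribute $\lesssim\rho^3\int_{-3\la}^{3\la}\ka(t+i\rho)\,dt$. Since $\ka\to1$, these bounds and Lemma \ref{needle} give $\delta$.

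At scale $k$ the distribution of each vertex is $\lesssim\Th_k^2\,d\mu$. By Chebyshev's inequality, $\sum_{j\ge0}(1+j)^{-2}s_{k-j}(p)/\Th_{k-1}(p)$ is bounded in probability. So the rescaled densities grow at most like $\log^2r$, which gives tightness and controls the tails of the kernels in $U^\chi$. In the same way, in the limit $U^\chi_0(\tau)$ is independent of $\tau$ at each of the three vertices.

Let $\mu_\infty$ be the limit and $q$ one of its vertices. Let $D_q$ be the dilation by $2$ about $q$, and let $\tilde\mu(S)=2\mu_\infty(D_q^{-1}S)$. Up to sign, $U_0^\chi(q,\cdot)$ is the Poisson integral of the distribution of the slope under $\mu_\infty-\tilde\mu$, with the weight $\chi(y_q-y)/(y_q-y)$. Since it is constant, $\mu_\infty-\tilde\mu$ is invariant under horizontal translations off the line $y=y_q$.

Subtract from $\mu_\infty$ its largest horizontally invariant minorant. The remainder $\mu^*$ satisfies $\mu^*(D_qS)=2\mu^*(S)$ off that line. For two vertices, $D_q^{-j}D_{q'}^j$ is the translation by $(1-2^{-j})(q-q')$. Hence $\partial_{q-q'}\mu^*=0$ for large $|y|$. The vertices are not collinear, so there $\mu^*$ is horizontally invariant, and therefore zero. By dilation $\mu^*=0$ off the line $y=y_q$, for each vertex $q$. So $\mu^*=0$.
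\end{proof}

\section{Layers}\label{layers}

A {\it family} for a critical sequence consists, for each $n$, of finitely many discs $Q$ of radius $c_02^{-k(Q)}$, numbers $\Th_Q>0$, and real functions $\psi_Q$. These are supported in $\frac12Q$ and are uniformly smooth after rescaling. On the disjoint union of the discs put
$$
\m=\sum_Q\Th_Q^2\,\mu|_Q .
$$
For $u=\Th,s,K,\dots$ we write $u_{(j)}=u_{k(Q)+j}/\Th_Q$ on $Q$. For $f$ and $w$ we only shift the index. We require $\|\m\|\asymp1$ and
\begin{itemize}
\item[(F1)] for every $J$, discs with $|k(Q)-k(Q')|\le J$ are disjoint when $n$ is large;
\item[(F2)] $\Th_{(0)}(\cdot,i)\lesssim1$.
\end{itemize}
Thus $\int s_{(j)}^2\,d\m\lesssim\ka$ for all $j$, and $\sum_{|j|\le J}\int s_{(j)}^2\,d\m\lesssim\ka$ with a constant independent of $J$. A family is a {\it layer} if also
\begin{itemize}
\item[(F3)] $\mu(Q)\gtrsim\Th_Q2^{-k(Q)}$;
\item[(F4)] for every $R$ there are $m_j>0$ with $\sum m_j<\infty$ such that, for each $j\ge0$ and each $R'$, we have $\int f_{(-j)}\,d\m\le m_j$ on $\{|t|\le R,\ b\le R'\}$ when $n$ is large.
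\end{itemize}

Let $\sum_k\chi(2^ky)=1$, with $\chi\ge0$ even, smooth and supported in $\frac12\le|y|\le2$. Inserting $\chi(2^k(y_p-y_q))$ in the definition of $F$, we get $F=\sum F_k$, with $F_k$ analytic in $\tau$. The functions $|\Im F_k|$, $b|F_k'|$ and $b^2|F''_k|$ are bounded by $s_k$. They are also bounded by $2h_k$, where
$$
h_k(p,\tau)=\int\chi(2^k(y_p-y_q))\frac{b\,|y_p-y_q|}{|(p-q)_\tau|^2}\,d\mu(q)
$$
is non-negative and harmonic in $\tau$. By (F2), $\int h_{(j)}(\cdot,i)\,d\m\lesssim1+|j|$. Put
$$
\cN_M(\tau)=\sum_{|j|\le M}\int\psi F_{(j)}\,d\m,\qquad N_M=\Im\cN_M .
$$
Then
\begin{equation}\label{triv}
|N_M|+b|\cN_M'|+b^2|\cN_M''|\lesssim\sqrt{M\ka}.
\end{equation}

In this section $\tau$ stays in a {\it box} $\{|t|\le R,\ b\le R\}$, on which constants may depend. By $\eta(M)$ we denote quantities that tend to $0$ as $M\to\infty$. We write $\xi_k=\Im(c_1bF_k'+c_2F_k)$, where $c_1$ is complex, $c_2$ is real, and both are bounded.

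\begin{lemma}\label{basic}
For a layer the following estimates hold, with constants independent of $J,M,\la$.
\begin{itemize}
\item[(a)] $\m\{\Th_{(0)}\le\la\}\lesssim\la$, and
$\int_{\Th_{(0)}\ge\la}w_{(j)}\,d\m\lesssim J^{-1}+(J+|j|)\sqrt\ka/\la$.
\item[(b)] $\sum_{M<j\le J}\int|\xi_{(-j)}|\,d\m\le\eta(M)\sqrt\ka$.
\item[(c)] $\sum_{|j|\le M}\int_{\Th_{(0)}\ge\la}|\xi_{(j)}|\,d\m\lesssim\sqrt\ka\,\big(M^{-1}+M^C(\sqrt\ka/\la)^{1/2}\big)$.
\item[(d)] $|\sum_{M<j\le J}\int\psi\xi_{(j)}\,d\m|\lesssim e_M(\tau)$, where $e_M\ge0$ is harmonic and $e_M(i)\lesssim2^{-M/2}$.
\end{itemize}
In particular,
\begin{equation}\label{faster}
|N_M|\lesssim\sqrt\ka\,\big(M^{-1}+M^C\ka^{1/8}\big).
\end{equation}
\end{lemma}

\begin{proof}
(a) In the $\tau$-picture $Q$ is covered by $O(1/b)$ discs of diameter $2^{-k(Q)}$. With (F3) this gives the first bound. For $1\le j'\le J$, telescoping $\Gamma$ and $\Th$ gives $w_{(j)}\lesssim w_{(-j')}+S/\Th_{(0)}$, where $S$ is a sum of $O(J+|j|)$ terms $s_{(\cdot)}$. Average over $j'$ and use (F4).

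(b) Expand $\xi_k$ by \eqref{tails}. By Lemma \ref{flat}, (F4) and Cauchy--Schwarz, the term with index $a$ contributes $\lesssim2^{-a}\sqrt{\ka(\tau^a)}\,(\sum_{j>M}m_j)^{1/2}$. For $a\gg\log J$ use instead the trivial bound $2^{-a}\sqrt{J\ka(\tau^a)}$. Sum by Lemma \ref{anc}.

(c) Argue in the same way, using (a) with $J=M^4$ for $a\le C\log M$. Note that $\Th_{(0)}(\tau^a)\ge2^{-a}\Th_{(0)}(\tau)$.

(d) By antisymmetry we can take
$$
e_M(\tau)=\sum_Q\Th_Q\iint_{|y_p-y_q|\le2^{-k(Q)-M}}|\psi_Q(p)-\psi_Q(q)|\frac{b\,|y_p-y_q|}{|(p-q)_\tau|^2}\,d\mu\,d\mu .
$$
Splitting dyadically in $|p-q|$, we get
$$
e_M(i)\lesssim\sum_j\min(1,2^{-j})\min(1,2^{j-M})\int\Th_{(j)}\,d\m .
$$
The last integral is $\lesssim1+|j|$.

Finally, \eqref{faster} follows from (a) and (c) with $\la=\ka^{1/4}$.
\end{proof}

Estimate \eqref{faster} says that $N_M$ decreases faster than $\sqrt\ka$. The next lemma points the other way. Observe that $\nabla N_M\cdot\nabla L=\Im(\cN_M'\bar\zeta)$.

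\begin{lemma}\label{elast}
For a layer, wherever $\ka\le B$,
$$
b^2\big|\Im(\cN_M'\bar\zeta)-|\zeta|^2N_M\big|\le\eta(M)+C_M\,b\|F'-\zeta F\| .
$$
Here $\eta$ and $C_M$ may depend on $B$.
\end{lemma}

\begin{proof}
Take $c_1=b\bar\zeta$ and $c_2=-b^2|\zeta|^2$. The left side is $|\sum_{|j|\le M}\int\psi\xi_{(j)}\,d\m|$, and $\xi=\sum_k\xi_k$ has norm $\lesssim b\|F'-\zeta F\|$. We work in the $\tau$-picture.

{\it Step 1.} Let $\La$ be a large power of $M$. On each $Q$ take a smooth partition of unity at scale $2^{-k(Q)}$. Call one of its $O(1/b)$ pieces good if its support contains a point of $Q$ where
$$
\Th_{(0)}\ge M^{-2},\qquad \Th_{(-j)}\le\La(1+j)^2\quad(j\ge0).
$$
Let $\omega$ be the sum of the good pieces. Where $\omega<1$, either $\Th_{(0)}\notin[M^{-2},\La/2]$ or $\sum_{j\ge0}(1+j)^{-2}s_{(-j)}\ge\La/2$. By Lemma \ref{basic}(a),(c) and Chebyshev's inequality, replacing $\psi$ by $\psi\omega$ costs $\eta(M)$. We may then add all terms with $j>M$: as in the proof of (d), they total $\lesssim2^{-M/2}(\La+\sqrt B)$.

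{\it Step 2.} Let $M'\gg\La^2$, and let $p$ be in the support of $\psi_Q\omega$. Use units in which $k(Q)=0$, $\Th_Q=1$, $p=0$, and write $\mu$ for the measure of the picture. By the bounds of Step 1, at least half of the integers $j\in[M',2M']$ are doubling:
$$
\mu(B(0,8r))\le2^{100}\mu(B(0,r)),\qquad r=2^j .
$$
For such $j$ let $\Pi$ be the mean with respect to $\Omega(\cdot/r)\mu$. Split $\xi=\xi^c+\xi^f$, where $\xi^c=\sum_{k<-j-4}\xi_k$. Then
\begin{equation}\label{split}
\sum_{k\ge-M}\xi_k(0)=\big(\xi(0)-\Pi\xi\big)+\big(\Pi\xi^c-\xi^c(0)\big)+\Pi\xi^f-\sum_{M<k\le j+4}\xi_{-k}(0).
\end{equation}
Lemma \ref{basic}(b) handles the last sum.

The kernel of $\xi^c$ vanishes for $|y|\le16r$, and its gradient is $O(|z|^{-1}|y|^{-1})$; on $|y|\asymp h$ it is $O(|z|^{-2})$. So the second term is bounded by a constant times
$$
\mathcal E=\sum_{a\ge2}2^{-a/2}\Th_{-j-a}\,(f_{-j-2}+f_{-j-a}).
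$$

By antisymmetry,
$$
\mu(B(0,r))\,|\Pi\xi^f|\lesssim\iint_{|y_q-y_{q'}|\lesssim r}|\Omega(q/r)-\Omega(q'/r)|\frac{|y_q-y_{q'}|}{|q-q'|^2}\,d\mu\,d\mu .
$$
Pairs with a point outside $B(0,4r)$ contribute $\lesssim\mathcal E\mu(B(0,r))$. For the other pairs we may assume $|y_q|\ge|y_{q'}|$. The integrand is then $\lesssim r^{-1}\min(1,|y_q|/|q-q'|)$. Integrate in $q'$ and telescope the densities at $q$. The result is
$$
\lesssim(|y_q|/r)^{1/2}\big(\Th_{-j-5}(0)+\tilde s(q)\big),\qquad \tilde s=\sum_{a\ge-5}2^{-a/4}s_{-j+a}.
$$
Hence $|\Pi\xi^f|\lesssim\mathcal E+f_{-j-2}^{1/2}\,\bar s$, where $\bar s^2$ is the mean of $\tilde s^2$ over $B(0,4r)$. Averaging over discs of a fixed radius is bounded in $L^1(\mu)$, so $\int\bar s^2\,d\m\lesssim B$.

Average \eqref{split} over the doubling $j$ and integrate against $\psi\omega\,d\m$. The terms of $\mathcal E$ with $a>M'$ tend to $0$ as $M'\to\infty$, by Step 1. In the other terms the density has $L^2(\m)$ norm $\lesssim\La+\sqrt{M'B}$, by (F1). So the two middle terms of \eqref{split} contribute
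$$
\lesssim o(1)+(\La+\sqrt{M'B})\Big(\frac1{M'}\sum_{j\ge M'}m_j\Big)^{1/2},
$$
which is small for large $M'$.

{\it Step 3.} The first term of \eqref{split} gives $\int\xi\,\sum\Psi\,d\mu$, with one function $\Psi$ for each good piece. Each $\Psi$ has mean zero. Up to constants depending on $M$, it is bounded by $\Th_Q$ and is Lipschitz at scale $2^{-k(Q)}$. It lives in a disc $D$ of that size with $\mu(3D)\lesssim b\,\Th_Q2^{-k(Q)}$. Discs of one size have bounded overlap. For $k(Q')\ge k(Q)$,
$$
|\langle\Psi,\Psi'\rangle|\lesssim2^{k(Q)-k(Q')}(\Th_Q^2+\Th_{Q'}^2)\,\mu(D').
$$
Summing over the pairs that meet, we get $\|\sum\Psi\|^2\lesssim\sum_Q\Th_Q^32^{-k(Q)}\lesssim1$, by (F3).
\end{proof}

The error $\eta(M)$ cannot be summed over a long hyperbolic time. So we show next that $N_M$ hardly moves at the times when it moves slowly.

\begin{lemma}\label{LP}
Let $\rho$ be a measure on $\R\times[-C,C]$. Put
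$$
D(u,b)=\sup_\Phi\Big|\frac1b\int(\partial_1\Phi)\Big(\frac{x-u}b,y\Big)\,d\rho\Big|,
$$
where $\Phi$ is supported in $|x|\le1$ and $\|\Phi\|_{C^{10}}\le1$. Then
$$
\iint_{\rho\{|x-u|\le20b\}\le\la b}D(u,b)^2\,\frac{du\,db}b\lesssim\la\|\rho\|.
$$
\end{lemma}

\begin{proof}
Let $\rho_l$ be the $x$-marginal of $e^{icly}\rho$, with $c$ a small constant. For a dyadic interval $I$, let $d_I\rho_l$ be the difference of its mean densities on the two halves. Then
$$
\sum_{\rho_0(I)\le\la|I|}|d_I\rho_l|^2|I|\lesssim\la\|\rho\|.
$$
Indeed, $\rho_l$ is a combination of four positive measures $\le\rho_0$. For each of them apply to the mean densities the concave function equal to $8\la v-v^2$ on $[0,4\la]$ and constant afterwards, and telescope.

Now $[u-b,u+b]$ lies in an interval $I$ with $|I|\le16b$ from one of three shifted dyadic lattices. Expand $\partial_1\Phi$ in a Fourier series in $y$ and a Haar series on $I$. This gives
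$$
D\lesssim\sum_l(1+|l|)^{-2}\sum_{j\ge0}2^{-j}\Big(2^{-j}\sum_{I'\subset I,\ |I'|=2^{-j}|I|}|d_{I'}\rho_l|^2\Big)^{1/2}.
$$
The densities on these $I'$ are $\lesssim2^j\la$, so Minkowski's inequality finishes the proof.
\end{proof}

We now derive an estimate for $\cN_M''$ that holds for any family. Fix $M,B$ and large numbers $\La,R_1$. We describe it for one disc, centered at $0$, in units with $k(Q)=0$, $\Th_Q=1$. Different discs are added with the weights given by $\m$.

Splitting $\psi_Q$ into boundedly many pieces, we may assume that it is non-negative and lives in a thin horizontal strip. Put $\mu'=\psi_Q\mu$. The kernel of $\sum_{|j|\le M}F_j$ then sees only two horizontal strips at a positive distance from the thin one. Let $\mu''$ be the part of $\mu$ in these strips with $|x|\le R_1$. In the $\tau$-picture put
$$
H(z,\tau)=\int\frac{|y_z-y_q|}{|z-q|^2}\,\frac{d\mu''(q)}b .
$$
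For a fixed point $z$ of the original plane this is harmonic in $\tau$.

A {\it cell} is the part $I_u$ of the thin strip where $|X-u|\le20$. The values of $H$ on a cell are comparable. We give the cells the {\it weight} $\mu'(I_u)\,du$, and we put
$$
\delta=\mu'(I_u)/b,\qquad a=D^0(\mu')/\delta,\qquad v=\sum_{l\ge0}2^{-l}D^l(\mu'').
$$
Here
$$
D^l(\rho)=\sup_\Phi\Big|\frac1{2^lb}\int(\partial_1\Phi)(2^{-l}(X-u),y)\,d\rho\Big|,
$$
with $\Phi$ as above. Thus $a\lesssim1$ and $v\lesssim H$. We claim that
\begin{equation}\label{second}
b^2|\cN_M''|\lesssim\int_{H\lesssim\La}(a+v)\,v\ d(\text{weight})+\mathcal R+b^2/R_1,
\end{equation}
where
$$
\mathcal R^2=\frac{\mathcal H}\La\sum_k\|b^2F_k''\|^2,\qquad\mathcal H=\int H\psi\,d\m .
$$

Let $\omega$ be a smooth function of $H/\La$, equal to $1$ for $H\le\La$ and to $0$ for $H\ge2\La$. The part of $b^2\cN''_M$ with the factor $1-\omega$ is $\lesssim\mathcal R$. The mass with $|x|>R_1$ contributes $\lesssim b^2/R_1$. What remains is
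$$
\int\omega\,\partial_Xg\,d\mu'=\int\partial_X(\omega g)\,d\mu'-\int g\,\partial_X\omega\,d\mu',
$$
where $g$ is the convolution of $\mu''/b$ with $\sum_{|j|\le M}\chi(2^jy)\,y^2\,\partial_X(X+iy)^{-1}$. This kernel and the kernel of $\partial_XH$ are $X$-derivatives. So $g$, its derivatives and $\partial_X\omega$ are $O(v)$ on a cell. A continuous partition of unity in $X$ now gives \eqref{second}.

Let $\|\cdot\|_*$ be the $L^2$ norm on the cells with $H\lesssim\La$, with respect to the weight times $dt\,db/b$ on the box. Let $v^{>W}$ be the part of $v$ with $2^l>W$. Call a cell {\it light} if $\mu''\{|X-u|\le CW\}\le\la b$. Lemma \ref{LP} gives
\begin{equation}\label{norms}
\begin{gathered}
\|a\1_{\delta\asymp2^{-m}}\|_*\lesssim1,\qquad \|v\|_*^2\lesssim\La,\\
\|v^{>W}\|_*^2\lesssim\La/W,\qquad \|v\1_{\rm light}\|_*^2\lesssim\la+\La/W .
\end{gathered}
\end{equation}
For the first bound, fix $t$ and apply the lemma to $\mu'$ in the coordinates $(x+ty,y)$. For the others, fix $p$ in the support of $\mu'$ and apply it to the image of $\mu''$ under $q\mapsto(t_{pq},y_q)$. At scale $2^lb$ this image has density $\lesssim2^l\La$. Then integrate in $p$.

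Run the Brownian motion from a point of a fixed compact set, and stop it at $T_B$ or on leaving the box. Call a term {\it negligible} if the choice of parameters makes the expected integral of its square against $ds/b^2$ as small as we wish. We allow an additional stopping of small probability. The Green function is $\lesssim b$ apart from its logarithmic pole. The pole is harmless, since by \eqref{triv} we may truncate every term at a constant.

The following terms in \eqref{second} are negligible.
\begin{itemize}
\item The term $b^2/R_1$, for large $R_1$.
\item The term $\mathcal R$, for large $\La$. Stop when the positive harmonic function $\mathcal H$ reaches $\sqrt\La$. Then apply It\^o's formula to $\sum_k(b^2\|F_k'\|^2+C\|\Im F_k\|^2)$. This function is $\lesssim B$, and its Laplacian dominates $\sum b^2\|F_k''\|^2$.
\item The light cells, for large $W$ and small $\la$, by \eqref{norms}.
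\item Any set of cells whose weight is small enough at every $\tau$, by Cauchy--Schwarz and \eqref{norms}.
\end{itemize}

\begin{lemma}\label{slow}
For a layer and the stopped path,
$$
\lim_{\ep\to0}\limsup_{n\to\infty}\ \E\int\1_{\{b|\cN_M'|\le\ep\}}|\cN_M'|^2\,ds=0 .
$$
\end{lemma}

\begin{proof}
Cells with very small $\delta$ have small weight, by (F3). So do the non-light cells with very large $\delta$, by Lemma \ref{basic}(a) and Lemma \ref{flat}. On the remaining cells $a$ and $v$ have bounded norms. Hence $b^2|\cN_M''|\le V_1+V_2$, where $V_2$ is negligible and $\E\int V_1\,ds/b^2$ is bounded independently of $n$.

Put $g=\cN_M'$. Since $\nabla^2(bg)=2ig'$ and $|\nabla(bg)|^2\ge|g|^2/2$, convexity gives
$$
\ep\,\nabla^2\sqrt{b^2|g|^2+\ep^2}\ge c|g|^2\1_{\{b|g|\le\ep\}}-2|g'|\min(\ep,b|g|).
$$
By \eqref{triv}, $b|g|$ is bounded, and so is $\E\int|g|^2ds$ from every starting point. Thus the additional stopping costs little. By It\^o's formula the rest of the expectation is
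$$
\lesssim\ep+\ep\,\E\int V_1\frac{ds}{b^2}+\Big(\E\int V_2^2\,\frac{ds}{b^2}\Big)^{1/2}. \qedhere
$$
\end{proof}

\begin{prop}\label{steer}
For a layer there are no $t_*\in\R$ and $c>0$ with the following property: for all small $b$ and large $M$, on the hyperbolic unit disc about $t_*+ib$,
$$
c\le\lim_n\ka\le1/c,\qquad \lim_n|N_M|\ge c .
$$
\end{prop}

\begin{proof}
Suppose there are. Fix a box with $R>|t_*|+1$. Let $q$ be large and $M_0=q^4$. Start the path at a point $\tau_0$ near $t_*+ie^{-q^3}$ from which the sequence is still critical, and define $Y,\mathcal A$ from there. Stop at the time $T$ when $\langle Y\rangle=1$. Stop {\it early} if, before that, the path leaves the box or hits $\R$, or $|L-L(\tau_0)|=q^2$, or $\mathcal A=1$, or $e_M=2^{-M/4}$ for some $M\ge M_0$. By Harnack's inequality $e_M(\tau_0)\lesssim e^{q^3}2^{-M/2}$, so $\mathbb P(\text{early})\lesssim e^{-q^3}$. By Lemma \ref{basic}, up to time $T$,
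\begin{equation}\label{cauchy}
|N_{M'}-N_M|\lesssim\eta(M)\sqrt\ka+2^{-M/4},\qquad M_0\le M\le M'.
\end{equation}

Keeping $q$ fixed, choose $M_1$ large, then $\ep$ small, then $M_2$ large, and put $N=N_{M_2}$. Call a time fast if $b|\cN_{M_1}'|>\ep$, and let $S_s\le1$ be the part of $\langle Y\rangle_s$ accumulated at fast times. We claim that
$$
\E\int_0^T|N\,dS-d\langle N,Y\rangle|
$$
is as small as we wish. At the other times $N$ gains little quadratic variation, by \eqref{cauchy} and Lemma \ref{slow}. So these times contribute little, by Cauchy--Schwarz. The fast times satisfy $\E\int ds/b^2\le C(q,M_1)\ep^{-2}$, and there we apply Lemma \ref{elast} and $\E\mathcal A_T\to0$.

Now apply It\^o's formula to $Ne^{qS}Z$, where $Z=\exp(-qY-q^2\langle Y\rangle/2)$ is a bounded martingale. The drift is $qe^{qS}Z\,(N\,dS-d\langle N,Y\rangle)$. Therefore
$$
c/2\le e^q\,\E\big[Z_T|N(\tau_T)|\big].
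$$
On the other hand, $\sqrt\ka\lesssim e^Y$, and \eqref{faster} and \eqref{cauchy} give
$$
|N|\lesssim\eta(M_0)e^Y+M_0^Ce^{5Y/4}+2^{-M_0/4},
$$
with constants independent of $q$. For real $\la$ we have
$$
\E[Z_Te^{\la Y_T};\ \langle Y\rangle_T=1]\le e^{-\la q+\la^2/2}.
$$
Early stopping contributes at most $e^{Cq^2}\mathbb P(\text{early})^{1/2}$. So
$$
c\lesssim\eta(q^4)+q^Ce^{-q/4}+e^{Cq^2-q^3/2},
$$
which is false for large $q$.
\end{proof}

\section{Finishing the proof of Theorem \ref{main}}

It remains to prove Proposition \ref{key}. Take a quiet critical sequence, and let $\sigma$ be the random measure of Lemma \ref{blow}. There are two possibilities, and we exclude them in the next two lemmas.

To check (F4) we use an elementary bound. For a fixed radius $r$ and any measure $\rho$,
\begin{equation}\label{avg}
\int_Q\frac{\rho(B(p,2r))}{\mu(B(p,r))}\,d\mu(p)\lesssim\rho\Big(\bigcup_{p\in Q}B(p,2r)\Big).
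\end{equation}

\begin{lemma}[The first case]
It is impossible that, with positive probability, $\sigma$ is not concentrated at one point.
\end{lemma}

\begin{proof}
Otherwise there are $C_0$ and a compact set $\Sigma$ of measures with $\mathbb P(\sigma\in\Sigma)>0$, each of which gives mass $\ge1/C_0$ to two intervals in $(-C_0,C_0)$ at distance $\ge1/C_0$. Keep the triangles whose rescaled measures are within $o(1)$ of $\{dx\otimes\sigma:\sigma\in\Sigma\}$. To each of them attach the disc $Q=B(p,8C_02^{-k})$ and the number $\Th_Q=\Th_{k-1}(p,i)$.

Select discs in decreasing order of size. Each time, delete those that meet the selected $Q$ and have $k(Q)\le k\le k(Q)+J_n$, where $J_n\to\infty$ slowly. The curvature of $dx\otimes\sigma$ on a fixed disc is bounded for $\sigma\in\Sigma$, since the Cauchy operators between horizontal lines are uniformly bounded. So the triangles deleted with $Q$ have curvature $\lesssim\Th_Q^2\mu(Q)$, and $\|\m\|\gtrsim1$. Each $Q$ contains triangles of its own size with curvature $\gtrsim\Th_Q^2\mu(Q)$, so $\|\m\|\lesssim1$. Thus (F1)--(F3) hold.

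Now let $\sigma$ be the limit in law with $Q$ chosen according to $\m$, and put $\sigma_j=\sigma\{2^j\le|y|<2^{j+1}\}$. For $dx\otimes\sigma$ and large $j$ we have $\beta^2\Th\gtrsim\sigma_j$ at radius $2^{j+2}$. By (F1) and Fatou's lemma, $\sum_j\E\sigma_j<\infty$.

Let us check (F4). Consider the fraction of the mass of a disc of radius $2^j$, in the $\tau$-picture, that lies at heights $\asymp2^l$. Its mean over $Q$ is $\lesssim\sigma\{|y|\asymp2^l\}+o(1)$. If the width $2^jb$ is bounded, this follows from \eqref{avg}, since the union there lies in a tube of bounded width. If the width is large, it follows directly from weak convergence. So (F4) holds with
$$
m_j=C2^{-j/2}+C\sum_{0\le l\le j+3}2^{(l-j)/2}\E\sigma_l .
$$

Finally, in rescaled coordinates take $\psi_Q=(\bar y-y)\omega$. Here $\omega$ is a bump equal to $1$ on $\frac14Q$, and $\bar y$ makes the mean of $\psi_Q$ zero. In the limit $n\to\infty$, the sum $\sum_{|j|\le M}\Im F_{(j)}$ does not depend on $\tau$. As $M\to\infty$ it tends to
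$$
\pi\big(\sigma(y,\infty)-\sigma(-\infty,y)\big).
$$
This function is non-increasing, and its integral against $\psi_Q$ is bounded below for $\sigma\in\Sigma$. So for large $M$, $\lim_nN_M$ is a constant $\ge c$, while $\lim_n\ka=1$. This contradicts Proposition \ref{steer}.
\end{proof}

\begin{lemma}[The second case]
It is impossible that $\sigma$ is almost surely concentrated at one point.
\end{lemma}

\begin{proof}
{\it Step 1: a family.} In this case a vertex of the limit triangle lies off the line that carries the limit measure. Reflecting in the origin if necessary, we may assume that with positive probability it lies below the line. Recall that a vertex has distribution $\lesssim\Th_k^2\,d\mu$. Covering these vertices, we get discs $Q$ of radius $2^{-k(Q)}/100$ and numbers $\Th_Q$ with two properties. First, $\sum\Th_Q^2\mu(\frac14Q)\gtrsim1$. Second, the rescaled measures approach length on a horizontal line, at a height in $[1,2]$ above the center. In particular,
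$$
d_Q:=2^{k(Q)}\mu(Q)/\Th_Q\to0\quad\text{uniformly}.
$$

We may assume that the discs $3Q$ of one size are disjoint and that different sizes differ greatly. An odd kernel shows that $s_{k(Q)}\gtrsim\Th_Q$ on $3Q$, so $\sum\Th_Q^2\mu(3Q)\lesssim1$. If $Q'$ meets $Q$ and $0<k(Q')-k(Q)\le J$, then $\Th_{Q'}=o(\Th_Q)$. Hence we get (F1) by deleting discs of total $\m$-measure $o(1)$.

Let $\psi_Q\ge0$ be a bump equal to $1$ on $\frac14Q$. We have a family for which $N_3$ tends to a positive constant, locally uniformly. It is not a layer, because (F3) fails.

{\it Step 2: the mass in the discs must concentrate.} We claim that for some choice of parameters, with probability bounded below, the stopped path reaches a point where the non-light cells with $\delta\ge\delta_0$ have weight bounded below.

Suppose not. We show that then all of \eqref{second} is negligible for $M=3$. The cells with $\delta\ge\delta_0$ are negligible by assumption. On $b\ge\delta_0$ we have $\cN_3''\to0$. The cells with $\delta\le d_Q^2$ have weight $o(1)$.

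By Lemma \ref{sq}, apart from discs of $\m$-measure $o(1)$, there is a nearly horizontal line $\ell_Q$ with $\int\dist(q,\ell_Q)^2d\mu''\le d_Q^{1/2}$. Define $\tilde H$ like $H$, with the extra factor $\dist(q,\ell_Q)$. The positive harmonic function $\int d_Q^{-1/8}\tilde H\psi\,d\m$ is $o(1)$ at $i$. So we may also discard the cells where $\tilde H>d_Q^{1/8}$.

Divide the remaining cells into classes by $\max(\delta,b)\asymp2^{-m}$, where $2^{-m}\lesssim\delta_0$. In class $m$ put $W=2^{\eta m}$, where $\eta$ is a small absolute constant. Pass to the picture of the ancestor $\tau^l$ with $2^l\asymp CW$, and call its measure $\rho$. The region $|X-u|\le W$ becomes a narrow box. In a fixed enlargement of this box, within the strips of $\mu''$, the mass of $\rho$ is $\lesssim\La W$. There the integral of the distance to a horizontal line is $\lesssim\La W^22^{-m/16}$, by the bound on $\tilde H$ and since $\ell_Q$ has inclination $\lesssim Wb$. This is below $W^{-200}$.

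Call the cell regular if $S^2=\sum_{|j|\le11\log_2W}s_j^2$ has $\rho$-integral at most $W^{-100}$ over the enlarged box. By Chebyshev's inequality and Lemma \ref{anc}, the irregular cells of class $m$ have weight $\lesssim2^{-m}W^CB\le2^{-m/2}B$.

On a regular cell,
\begin{equation}\label{hole}
v-v^{>W}\lesssim\La/W .
\end{equation}
This is clear if the box has mass $\le W^{-3}$. Otherwise take an even bump $\phi$ on $\R$ with integral $1$, and let $K(z)=(\phi*\phi)(|z|)$. Pick $q_0$ in the box, within $W^{-50}$ of the line, with $S(q_0)\le W^{-15}$. Let $\omega$ be a dilate of $K$, centered at $q_0$, at a fixed small dyadic scale wider than the box. Let $c\lesssim\La W$ be the value of $K_j(q_0)$ at that scale.

Telescope from $q_0$ up to the radius $W^{10}$, and from there down at another point $q$ to a dyadic radius $r\asymp W^{-10}$. We find that the value of $K_j(q)$ at radius $r$ is $c+O(\La W^{-9})$, for all $q$ in the enlarged box outside a set of mass $W^{-70}$. Let $\rho_1$ be the projection to the horizontal line of the mass in that box, and let $\phi_r=r^{-1}\phi(\cdot/r)$. Expanding the square, we get
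\begin{multline*}
\int\omega\,(\phi_r*\rho_1-c)^2\,dX\\
=\int\omega\,(\phi_r*\phi_r*\rho_1)\,d\rho_1-2c\int\omega\,d\rho_1+c^2\int\omega\,dX+O(\La^2W^{-8}).
\end{multline*}
The three main terms cancel up to $O(\La^2W^{-8})$. Length on a horizontal line annihilates $\partial_1\Phi$. Returning to the $\tau$-picture multiplies masses by $2^l$, so $D^j(\mu'')\lesssim\La W^{-3}$ whenever $2^j\le W$. This proves \eqref{hole}.

Note that $\|a\1_{\text{class }m}\|_*\lesssim1$. By \eqref{norms} and \eqref{hole}, class $m$ contributes to \eqref{second} a term of $L^2(dt\,db/b)$ norm at most $C(\La,B,R_1)(W^{-1/2}+2^{-m/4})$. The sum over $m$ is small if $\delta_0$ is small.

Thus $\int b^2|\cN_3''|^2\,ds\to0$ in probability, for every box and every $B$. Let $T$ be the stopping time. Use a larger box, a larger $B$ and the Markov property at $T$. We see that $b^2\cN_3''\to0$ in probability on every fixed hyperbolic disc about $\tau_T$. Integrate up to the ancestor $\tau_T^l$. By \eqref{triv} and Lemma \ref{anc},
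$$
b|\cN_3'(\tau_T)|\lesssim2^{-l/6}\sqrt B+o(1)\quad\text{for every } l.
$$
Since $\nabla^2(b^2|\cN_3'|^2)\ge|\cN_3'|^2-Cb^2|\cN_3''|^2$, It\^o's formula shows that $\langle N_3\rangle_T\to0$ in probability. So $N_3(\tau_T)$ tends to a positive constant independent of $B$. But for a large box, $\ka(\tau_T)=1/B$ with probability at least $1/3$. For large $B$ this contradicts \eqref{triv}, and the claim follows.

{\it Step 3: a layer.} Let $h^+(p,\tau)$ be the part of $\sum_{|j|\le3}h_{(j)}$ that comes from the $\frac1{10}$-neighborhood of the horizontal line of Step 1. For each fixed $j$, the rest of $\int h_{(j)}\,d\m$ is a non-negative harmonic function that is $o(1)$ at $i$.

We need one more harmonic function. The function $h^+(p,\cdot)$ is the Poisson integral of a measure. Restrict this measure to the union of the intervals $[t-b,t+b]$ with $|t|\le R$, $b\le1$ and $h^+(p,t+ib)\le\la'$. Let $\tilde h$ be the Poisson integral of the restriction. Each such interval has mass $\lesssim\la'b$, so $\tilde h(p,i)\lesssim\la'$ by a covering argument. If $h^+\le\la'$ at an ancestor of $\tau$ of height at most $1$, then
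\begin{equation}\label{past}
h^+(p,\tau)\le\tilde h(p,\tau)+2\la' .
\end{equation}

Restart at a point $\tau_1$ given by Step 2. Since $d_Q\to0$, we have $\Im\tau_1\to0$. By the maximal inequality we can choose $\tau_1$ so that the remainders above are still $o(1)$, $\int h^+d\m$ is bounded, and $\int\tilde h\,d\m\le\sqrt{\la'}$ with $\la'$ small.

In the $\tau_1$-picture, take small discs $Q'\subset Q$ of a fixed radius in the non-light cells with $\delta\ge\delta_0$. Choose them disjoint, each carrying a fixed part of the mass of its cell, and so that the discs $\frac14Q'$ carry a fixed part of the weight. Keep the numbers $\Th_Q$, and take non-negative bumps as before. Then (F1) and (F3) hold. By Lemma \ref{flat}, $\Th_{(0)}$ is very large only on a small part of these discs. We discard that part and get (F2). Apart from discs of measure $o(1)$, the mass at heights $|y|\ge4$ is $o(1)$ in every bounded region. So \eqref{avg} gives (F4) with $m_j=C2^{-j/2}$.

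We now have a layer. For it $N=\lim_nN_M$ does not depend on $M\ge3$, and it equals $\lim_n\int\psi h^+d\m\ge0$. The cells were not light, so $h^+\gtrsim1$ at $\tau_1$ on most of the layer, with a constant independent of $\la'$. By \eqref{past}, in the new coordinates,
\begin{equation}\label{low}
\inf_{l\ge0}N(i2^l)>0 .
\end{equation}

{\it Step 4: the contradiction.} Let $\vf$ be the limit function of the restarted sequence, and write $N=\Im\cN$ with $\cN$ analytic. If $\vf$ is constant, then $N$ is bounded by \eqref{triv}. So it has a non-zero nontangential limit somewhere, contrary to Proposition \ref{steer}.

Suppose that $\vf$ is not constant, and let $\zeta=\vf'/\vf$. Lemma \ref{elast} gives $\Im(\cN'/\zeta-\cN)=0$. After adding a real constant to $\cN$, we get $\cN=c\vf$ with $c\ne0$. The function $\cN$ has finite nontangential limits almost everywhere. By Proposition \ref{steer} they are real, so $(\cN-i)/(\cN+i)$ is inner.

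By \eqref{faster}, on bounded sets $\Im\cN=o(|\cN|)$ as $\cN\to0$. At a singular boundary point of an inner function the cluster set is the whole closed disc \cite{G}. Hence $\cN$ extends meromorphically across $\R$. For the same reason it has no real zeros. So $-1/\cN$ is entire, real on $\R$, and maps the upper half-plane into itself. Therefore $-1/\cN=c_1\tau+c_2$ with $c_1>0$, which contradicts \eqref{low}.
\end{proof}

Proposition \ref{key} and Theorem \ref{main} are proved.

\section{Proof of Theorems \ref{cap} and \ref{indep}}\label{cons}

We use two standard facts about a measure with $\mu(B(p,r))\le\la r$ for all $p,r$; see \cite{To1}. The first is Melnikov's estimate \cite{Me}:
$$
\gamma(\operatorname{supp}\mu)\gtrsim\frac{\|\mu\|^{3/2}}{(\la^2\|\mu\|+c^2(\mu))^{1/2}} .
$$
The second is the $T1$ theorem of Nazarov--Treil--Volberg and Tolsa: if $c^2(\mu|_Q)\le\la^2\mu(Q)$ for all squares $Q$, then $\|\mathcal C_\mu\|\lesssim\la$.

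\begin{proof}[Proof of Theorem \ref{cap}]
Let $S=\sup_G\|\pi_\theta\mu\|_3^3$ and $\la=C(S/\|\mu\|)^{1/2}$. Fix one $\theta\in G$, and remove the points that project to the set where the maximal function of $\pi_\theta\mu$ exceeds $\la$. Their measure is $\lesssim S/\la^2$, so half of the mass remains. The remaining measure has growth $\lesssim\la$. By Theorem \ref{main} its curvature is $\lesssim|G|^{-A}S$. Now apply Melnikov's estimate.
\end{proof}

\begin{proof}[Proof of Theorem \ref{indep}]
One bounded projection gives $\mu(B(p,r))\le2r$. Every $\mu'\le\mu$ has $\|\pi_\theta\mu'\|_3^3\le\|\mu'\|$ on $G$, so $c^2(\mu')\lesssim|G|^{-A}\|\mu'\|$. The $T1$ theorem now bounds $\mathcal C_\mu$ and all $\mathcal C_{\mu_j}$. The last claim is Theorem \ref{cap} applied to finite sums of the $\mu_j$.
\end{proof}

\section{``Sharpness'' of Theorem \ref{main}}

A single direction is not enough. The natural measure on the four-corner Cantor set has a bounded projection, and the set has zero analytic capacity.

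A negative power of $|G|$ is also needed. By results of David and Murai (see \cite{Mu}), for large $M$ there is a Lipschitz graph with constant $M$ on which the Cauchy operator of the measure $dx$ has norm $\gtrsim\sqrt M$. The projections of this measure are uniformly bounded for $0\le\theta\le1/(2M)$. Applying Theorem \ref{indep} to long compact pieces of the graph, we see that $A\ge1$.

\section{Question on Favard length}

Can $L^3$ be replaced in Theorem \ref{cap} by $L^2$, or by mere absolute continuity? Can one take $A=1$? We do not know the answer to either question. Vitushkin's problem asks for more, since a set of positive Favard length provides only a different measure for each direction. Our argument uses in an essential way that one measure is observed from all directions.

\begin{thebibliography}{To3}

\bibitem[AT]{AT} J. Azzam, X. Tolsa, {\em Characterization of $n$-rectifiability in terms of Jones' square function: Part II}, Geom. Funct. Anal. {\bf 25} (2015), 1371--1412.

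\bibitem[CT]{CT} A. Chang, X. Tolsa, {\em Analytic capacity and projections}, J. Eur. Math. Soc. {\bf 22} (2020), 4121--4159.

\bibitem[D1]{D1} D. D\k{a}browski, {\em Quantitative Besicovitch projection theorem for irregular sets of directions}, arXiv:2211.16911.

\bibitem[D2]{D2} D. D\k{a}browski, {\em Favard length and quantitative rectifiability}, arXiv:2408.03919.

\bibitem[DV]{DV} D. D\k{a}browski, M. Villa, {\em Analytic capacity and dimension of sets with plenty of big projections}, arXiv:2204.05804.

\bibitem[Da]{Da} G. David, {\em Unrectifiable 1-sets have vanishing analytic capacity}, Rev. Mat. Iberoamericana {\bf 14} (1998), 369--479.

\bibitem[G]{G} J. Garnett, Bounded Analytic Functions. Academic Press, 1981.

\bibitem[GS]{GS} D. Girela-Sarri\'on, {\em Geometric conditions for the $L^2$-boundedness of singular integral operators with odd kernels with respect to measures with polynomial growth in $\R^d$}, J. Anal. Math. {\bf 137} (2019); arXiv:1505.07264.

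\bibitem[JM]{JM} P. Jones, T. Murai, {\em Positive analytic capacity but zero Buffon needle probability}, Pacific J. Math. {\bf 133} (1988), 99--114.

\bibitem[MO]{MO} H. Martikainen, T. Orponen, {\em Characterising the big pieces of Lipschitz graphs property using projections}, J. Eur. Math. Soc. {\bf 20} (2018), 1055--1073.

\bibitem[Ma]{Ma} P. Mattila, {\em Smooth maps, null-sets for integralgeometric measure and analytic capacity}, Ann. of Math. {\bf 123} (1986), 303--309.

\bibitem[MP]{MP} P. Mattila, D. Preiss, {\em Rectifiable measures in $\R^n$ and existence of principal values for singular integrals}, J. London Math. Soc. {\bf 52} (1995), 482--496.

\bibitem[Me]{Me} M. Melnikov, {\em Analytic capacity: discrete approach and curvature of measure}, Sb. Math. {\bf 186} (1995), 827--846.

\bibitem[Mu]{Mu} T. Murai, A Real Variable Method for the Cauchy Transform, and Analytic Capacity. Lecture Notes in Math. 1307, Springer, 1988.

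\bibitem[No]{No} R. Novikov, {\em An inversion formula for the attenuated X-ray transformation}, Ark. Mat. {\bf 40} (2002), 145--167.

\bibitem[Po]{Po} Ch. Pommerenke, Boundary Behaviour of Conformal Maps. Springer, 1992.

\bibitem[RV]{RV} A. Reznikov, A. Volberg, {\em Cauchy independent measures and super-additivity of analytic capacity}, preprint, 2012.

\bibitem[To1]{To1} X. Tolsa, Analytic Capacity, the Cauchy Transform, and Non-homogeneous Calder\'on--Zygmund Theory. Birkh\"auser, 2014.

\bibitem[To2]{To2} X. Tolsa, {\em Rectifiable measures, square functions involving densities, and the Cauchy transform}, Mem. Amer. Math. Soc. {\bf 245} (2017); arXiv:1408.6979.

\bibitem[To3]{To3} X. Tolsa, {\em Interactions between quantitative rectifiability, singular integrals, and boundary value problems for harmonic functions}, arXiv:2607.16457.

\end{thebibliography}
\end{document}
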